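\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LH}{\mathcal{LH}}
\newcommand{\FH}{\mathcal{FH}}
\newcommand{\RH}{\mathcal{RH}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\fh}{\operatorname{fh}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\flip}{\operatorname{flip}}

\title{The time complexity of ortho-convex hulls in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a set $P$ of $n$ points in $\R^d$, the smallest ortho-convex set $\LH(P)$ containing it, and its functional separately convex hull $\FH(P)$. We compute both hulls in $n^{\log_2 n}(nd)^{O(1)}$ time in every dimension, whereas the grid algorithm of Matou\v{s}ek and Plech\'a\v{c} works on $n^d$ points. We then prove, without any complexity assumption, that both bounds are nearly optimal for deterministic random access machines, even if the task is only to test one point for membership:
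(1)~When $d$ is part of the input, this takes $n^{\log_2 n-O(\log\log n)}$ time. In particular, the problem is not in~$\mathrm{P}$.
(2)~For fixed $d\ge 8$ and $\varepsilon>0$, it cannot be done in $O(n^{d-6-\varepsilon})$ time. For $\FH(P)$ this holds even for points in general position.
(3)~With one more dimension, the same lower bounds hold for deciding whether either hull has positive volume.
\end{abstract}

\section{Introduction}\label{sec:intro}

A subset of $\R^d$ is \emph{ortho-convex} if it contains every axis-parallel segment whose endpoints it contains. This is the basic case of restricted-orientation convexity~\cite{FW}. It has been known since the work of Ottmann et al.~\cite{OSW} that it leads to several different hulls of a finite set $P$. The \emph{ortho-convex hull} $\LH(P)$, also called the lamination hull, is the smallest ortho-convex superset of $P$. A function $f\colon\R^d\to\R$ is \emph{separately convex} if it is convex on every axis-parallel line, and the \emph{functional hull} of $P$ is
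\[
\FH(P)=\{x\in\R^d : f(x)\le \max_{p\in P} f(p)\text{ for every separately convex } f\}.
\]
A third hull, $\RH(P)$, is what remains of $\R^d$ after removing all open orthants that miss $P$. One has $\LH(P)\subseteq\FH(P)\subseteq\RH(P)$, and both inclusions can be strict. The functional hull matters in the calculus of variations, because separate convexity is rank-one convexity restricted to diagonal matrices~\cite{KMS,MP}.

In low dimensions these objects are well understood. Alegr\'ia-Galicia et al.~\cite{AOSU} find the orientation of the plane that minimizes the area of $\RH(P)$ in optimal $O(n\log n)$ time, and P\'erez-Lantero et al.~\cite{PSU} compute $\RH(P)$ in $\R^3$ within the same bound. Planar functional hulls for other sets of directions are treated by Fran\v{e}k and Matou\v{s}ek~\cite{FM} and by Meroni et al.~\cite{MMM}. For structural results on related hulls in higher dimensions see~\cite{AG,BAMN}.

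In any fixed dimension, membership in $\RH(P)$ takes linear time: one checks that each closed orthant at the query point meets $P$. The other two hulls have no such description. For instance, the Carath\'eodory number of $\FH$ is already infinite in $\R^3$~\cite{Mat}. Matou\v{s}ek and Plech\'a\v{c}~\cite{MP} compute $\FH(P)$ by pruning the grid of up to $n^d$ points spanned by $P$, and $\LH(P)$ can be grown on the same grid. To our knowledge, no better algorithm for general $d$ and no hardness result were known. For the ordinary convex hull, by comparison, membership is a linear program.

\subsection{Our work}

We determine the time needed to compute $\LH(P)$ and $\FH(P)$, up to lower-order terms in the exponent. All logarithms are binary.

The upper bound, in Section~\ref{sec:hulls}, comes from linear algebra. A multi-affine function that vanishes on $P$ vanishes on both hulls, and we show that this leaves only quasi-polynomially many candidate grid points, whatever the dimension.

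For the lower bounds we show in Section~\ref{sec:circuits} that the hull of few points can evaluate a circuit whose wires carry very large sets. In Section~\ref{sec:lower} we use these circuits to simulate an arbitrary computation, and apply the time hierarchy theorem~\cite{CR}. This route to unconditional bounds was used for games by Adachi et al.~\cite{AIK}, for consistency tests by Berkholz~\cite{Ber}, and recently for Weisfeiler--Leman equivalence~\cite{WL}. To lose almost nothing in the exponent, we adapt the simulation of random access machines by cyclic circuits due to Heath, Kolesnikov, and Ostrovsky~\cite{HKO} and Heath~\cite{Heath}.

An \emph{algorithm} is a deterministic word RAM with words of $(\log nd)^{O(1)}$ bits. Its instruction set is any fixed finite set of operations computable in time polynomial in the word length. Our hard instances have integer coordinates of $O(\log n)$ bits.

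\subsection{Our contributions}

We prove the following results.

\begin{itemize}
\item In every dimension, each of $\LH(P)$ and $\FH(P)$ is a union of at most $n^{1+\log n}$ grid cells, which can be listed in $n^{\log n}(nd)^{O(1)}$ time (Theorem~\ref{thm:upper}).

\item There is a constant $c_0$ such that membership in either hull cannot be decided in time $O(n^{\log n-c_0\log\log n})$ (Theorem~\ref{thm:unbounded}). The exponent of our algorithm is thus optimal up to a factor $1+o(1)$.

\item For fixed $d\ge8$ and $\varepsilon>0$, membership cannot be decided in $O(n^{d-6-\varepsilon})$ time (Theorem~\ref{thm:fixed}). The best exponent in dimension $d$ therefore lies between $d-6$ and $d$; we do not determine its exact value.

\item Both lower bounds hold for every notion of hull that lies between $\LH$ and $\FH$. With one more dimension, they hold for approximating the volume within any factor (Corollary~\ref{cor:volume}).

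\item For $\FH$, the bound in fixed dimension holds even if no two points share a coordinate (Corollary~\ref{cor:generic}).
\end{itemize}

\section{Ortho-convex and functional hulls of a point set}\label{sec:hulls}

\subsection{Definitions}

Two points are \emph{aligned} if they differ in exactly one coordinate. We say that $x$ is \emph{between} $u$ and $v$ if $u,v$ are aligned and $x$ lies in the open segment joining them. A finite set $S$ \emph{rests on} $P$ if every point of $S\setminus P$ is between two points of $S\cup P$. Boxes are axis-parallel and may be degenerate. Note that $\FH(P)$ is ortho-convex, that it lies in the convex hull of $P$, and that $Q\subseteq \FH(P)$ implies $\FH(Q)\subseteq\FH(P)$.

A \emph{grid} is a product $G=G_1\times\dots\times G_d$ of finite subsets of $\R$. A \emph{cell} is a product whose $i$-th factor is either an element of $G_i$ or an open interval bounded by consecutive elements of $G_i$. For $S\subseteq G$, let $\langle S\rangle$ be the union of the cells that have all their vertices in $S$. A box is the ortho-convex hull of its vertices, so $\langle S\rangle\subseteq\LH(S)$.

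The description of $\FH(P)$ in the next lemma is due to Matou\v{s}ek and Plech\'a\v{c}~\cite{MP}. We include a proof of the form that we use.

\begin{lemma}\label{lem:grid}
Let $G$ be a grid containing $P$.
\begin{enumerate}
\item[(a)] Every finite set that rests on $P$ is contained in $\FH(P)$.
\item[(b)] The set $\FH(P)\cap G$ rests on $P$, and $\FH(P)=\langle\FH(P)\cap G\rangle$.
\item[(c)] $\LH(P)=\langle S\rangle$, where $S$ is the smallest set that contains $P$ and contains every point of $G$ between two of its own points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S$ rest on $P$, let $f$ be separately convex, and let $x$ be the lexicographically largest maximizer of $f$ on $S\cup P$. If $x$ were between two points of $S\cup P$, both would be maximizers and one would be larger than $x$. Hence $x\in P$.

(b) Starting from $G$, repeatedly delete a point that is neither in $P$ nor between two remaining points. The final set $S$ rests on $P$, so $\langle S\rangle\subseteq\FH(P)$. For the converse we construct a nonnegative separately convex function with zero set $\langle S\rangle$.

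Extend each $G_i$ indefinitely in both directions by unit steps. Choose $\lambda\ge2$ such that the middle one of any three consecutive values is a convex combination of the other two with weights at least $1/\lambda$. Put $f=0$ on $S$, put $f=\lambda^{-j}$ at the $j$-th deleted point, and put $f=\lambda^{r}$ at the points of the extended grid at $\ell_1$-distance $r\ge1$ from $G$.

Consider a grid point $x$ with $f(x)>0$ and a direction $i$. If $x\notin G$ and $\min G_i<x_i<\max G_i$, both neighbors of $x$ in direction $i$ have value $f(x)$. In every other case one of them has value at least $\lambda f(x)$. Thus $f$ is convex along all grid lines. Interpolate it multi-affinely on each cell. On any axis-parallel line the result is a convex combination of its restrictions to grid lines, so it is convex. Its zero set is $\langle S\rangle$.

(c) It suffices to see that $\langle S\rangle$ is ortho-convex. Let $u,v\in\langle S\rangle$ be aligned, say with $u_1<v_1$, and let $I\times C$ and $J\times C$ be their cells. For each vertex $c$ of $C$, the set $S$ contains $(\inf I,c)$, $(\sup J,c)$, and all grid points between them. These include the vertices of every cell met by the segment $\overline{uv}$.
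\end{proof}

\begin{lemma}\label{lem:monotone}
Let $\rho(x)=(\rho_1(x_1),\dots,\rho_d(x_d))$, where each $\rho_i$ is nondecreasing. Then $\rho(\FH(P))\subseteq\FH(\rho(P))$. If the $\rho_i$ are increasing bijections of $\R$, both hulls commute with $\rho$.
\end{lemma}

\begin{proof}
Let $G\supseteq P$ be any grid and $S=\FH(P)\cap G$. We show that $\rho(S)$ rests on $\rho(P)$. Otherwise there are a point $y\in\rho(S)\setminus\rho(P)$ and signs $\sigma_i$ such that no ray $\{y+t\sigma_ie_i:t>0\}$ meets $\rho(S)$. Take $x\in S\cap\rho^{-1}(y)$ maximizing $\sum_i\sigma_ix_i$. As $x\notin P$, some point $x+t\sigma_ie_i$ with $t>0$ is in $S$. Its image is $y$ or lies on one of the rays, and both cases are excluded. This proves the first claim. The second follows for $\FH$ by also using $\rho^{-1}$, and it is clear for $\LH$.
\end{proof}

\begin{observation}\label{obs}
(a) If a multi-affine function vanishes on $P$, or is positive on $P$, then the same holds on $\FH(P)$.
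(b) Suppose that $\FH(P)$ is covered by disjoint sets $W_j$, and that points from different sets are never aligned. Then $\FH(P)=\bigcup_j\FH(P\cap W_j)$.
\end{observation}

Part (a) holds because a multi-affine function and its negative are separately convex. Part (b) holds because $\FH(P)\cap G\cap W_j$ rests on $P\cap W_j$ for every grid $G\supseteq P$.

We call a finite set $Z$ \emph{scattered} if $\FH(Z)=Z$. Such a set has no aligned points. By Observation~\ref{obs}, every finite set on which the sum of the coordinates is constant is scattered.

\subsection{There is a quasi-polynomial number of cells}

For $x\in\R^d$, let $\varphi(x)\in\R^{2^d}$ be the vector of all products $\prod_{i\in I}x_i$ with $I\subseteq\{1,\dots,d\}$. Let $\rk S$ be the dimension of the linear span of $\varphi(S)$. The next proof follows the pattern of the Sauer--Shelah induction~\cite{Sauer}. For related inequalities on polynomials of bounded total degree, see Nie and Wang~\cite{NW}.

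\begin{lemma}\label{lem:rank}
If $S$ lies in a grid with at most $m\ge2$ values per coordinate, then $|S|\le(\rk S)^{\log m}$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $S'$ be the projection of $S$ that forgets the last coordinate, and let $S''\subseteq S'$ consist of the points with at least two preimages. Put $r=\rk S'$, $s=\rk S''$, and $a=\log m\ge1$, so that $r\ge s$.

We have $\varphi(y,t)=(\varphi(y),t\varphi(y))$. Projection to the first half maps the span of $\varphi(S)$ onto the span of $\varphi(S')$, and its kernel there contains $(0,\varphi(y))$ for all $y\in S''$. Hence $\rk S\ge r+s$. On the other hand,
\[
|S|\le|S'|+(m-1)|S''|\le r^a+(2^a-1)s^a\le(r+s)^a .
\]
The last step holds because it is an equality for $r=s$, and $(r+s)^a-r^a$ is nondecreasing in $r$.
\end{proof}

\subsection{Computing \boldmath{$\LH(P)$} and \boldmath{$\FH(P)$}}

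The algorithm has three steps.

\begin{enumerate}
\item \textbf{Normalize the coordinates.}
Using Lemma~\ref{lem:monotone}, replace the $n_i\le n$ values of the $i$-th coordinate by $2,4,\dots,2n_i$, and put $G_i=\{2,3,\dots,2n_i\}$. Each cell of the grid spanned by $P$ now contains exactly one point of $G=\prod_iG_i$. So it suffices to find the points of $G$ in each hull.

\item \textbf{List the candidates.}
Let $P_j$ be the projection of $P$ to the first $j$ coordinates, and let
\[
L_j=\{x\in G_1\times\dots\times G_j:\varphi(x)\in\operatorname{span}\varphi(P_j)\}.
\]
Every point of $L_{j+1}$ extends a point of $L_j$. Compute $L_1,\dots,L_d$ in turn by testing all extensions. To test $x$, compare the ranks of the Gram matrices of $\varphi(P_j)$ and $\varphi(P_j\cup\{x\})$. Their entries are $\varphi(u)\cdot\varphi(v)=\prod_i(1+u_iv_i)$, so the vectors $\varphi(u)$ are never written down.

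\item \textbf{Grow or prune.}
For $\LH(P)$, start with $S=P$ and add points of $L_d$ that are between two points of $S$, as long as possible. For $\FH(P)$, start with $S=L_d$ and delete points of $S\setminus P$ that are not between two points of $S$, as long as possible.
\end{enumerate}

If $x\in G\setminus L_d$, some multi-affine function vanishes on $P$ but not at $x$. Thus $L_d$ contains all grid points of both hulls, and growing is correct by Lemma~\ref{lem:grid}(c). Pruning never deletes a point of $\FH(P)\cap G$ by Lemma~\ref{lem:grid}(b), and it deletes all other points by Lemma~\ref{lem:grid}(a).

Since $\rk L_j\le n$, Lemma~\ref{lem:rank} with $m=2n$ gives $|L_j|\le n^{1+\log n}$. A test in Step~2 involves matrices of order at most $n+1$ with entries of $O(d\log n)$ bits, and takes $(nd)^{O(1)}$ time. In Step~3 we keep $L_d$ in a search tree. After each change, only the at most $2nd$ grid points aligned with the changed point have to be examined again. This proves our first result.

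\begin{theorem}\label{thm:upper}
For any $n$ points in $\R^d$, each of $\LH(P)$ and $\FH(P)$ is a union of at most $n^{1+\log n}$ cells of the grid spanned by $P$. These cells can be listed in $n^{\log n}(nd)^{O(1)}$ time.
\end{theorem}

\section{Hulls that evaluate circuits}\label{sec:circuits}

\subsection{Definitions}

For a finite set $X$ of lattice points, let $\lh(X)$ and $\fh(X)$ be the sets of lattice points of $\LH(X)$ and $\FH(X)$. By Lemma~\ref{lem:grid}(b) and ortho-convexity, every $x\in\fh(X)\setminus X$ is \emph{held} in some direction $i$, meaning that both points $x\pm e_i$ are in $\fh(X)$. We identify a box with integer vertices with its set of lattice points. Replacing a box by its vertices changes neither hull.

Let $U=\{0,\dots,M\}^k$. A \emph{box circuit} is a finite set of gates. Each gate is a box in $U$, the union of two gates, or the intersection of two gates, and cycles are allowed. Given an assignment of a set $X_g\subseteq U$ to each gate $g$, let $E_g$ be the box of $g$, or the union or intersection of the sets assigned to its inputs. The assignment is
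\[
\text{\emph{closed} if } X_g\supseteq\lh(E_g)\text{ for all }g,
\qquad
\text{\emph{supported} if } X_g\subseteq\fh(E_g)\text{ for all }g.
\]
A gate $g$ \emph{accepts} $x\in\Z^k$ if $x\in X_g$ in every closed assignment. It \emph{rejects} $x$ if $x\notin X_g$ in every supported assignment.

A set $P\subseteq\Z^k\times\Z^c$ \emph{represents} the circuit if each gate $g$ has a point $v_g\in\Z^c$ such that $(x,v_g)\in\LH(P)$ whenever $g$ accepts $x$, and $(x,v_g)\notin\FH(P)$ whenever $g$ rejects $x$. The goal of this section is to represent any circuit with few points and constant $c$.

\subsection{Networks of bars}

A \emph{network} consists of a finite set $V\subseteq\Z^c$ of \emph{nodes} and a family of \emph{bars}, which are segments joining aligned nodes, such that:
\begin{enumerate}
\item[(N1)] two bars that meet are perpendicular and meet at a node;
\item[(N2)] $\FH(V)$ is the union of $V$ and the bars.
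\end{enumerate}
Let each node $v$ \emph{carry} a finite, possibly empty, set $P_v\subseteq\Z^k$, and put $P=\bigcup_vP_v\times\{v\}$. The \emph{fibers} over a lattice point $v$ are $X^L_v=\{x:(x,v)\in\lh(P)\}$ and $X^F_v=\{x:(x,v)\in\fh(P)\}$. Restricting sets and functions to $\R^k\times\{v\}$ shows that $\lh(X^L_v)=X^L_v$ and $\fh(X^F_v)=X^F_v$.

\begin{lemma}\label{lem:fibers}
Let $v$ be a node.
\begin{enumerate}
\item[(a)] $X^L_v$ contains $P_v$, and it contains $X^L_u\cap X^L_w$ whenever $v$ is between $u$ and $w$.
\item[(b)] $X^F_v\subseteq\fh\bigl(P_v\cup\bigcup(X^F_u\cap X^F_w)\bigr)$, where the union ranges over all $u,w$ such that $u,v,w$ are consecutive nodes of a bar.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), note that $\FH(P)$ projects into $\FH(V)$. So if a point $(x,v')$ of $\fh(P)$ is held in one of the last $c$ directions, then $\FH(V)$ contains a segment in that direction centered at $v'$. By (N1) and (N2), $v'$ is an interior point of a bar with that direction.

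Let $u,v$ be consecutive nodes of a bar, and let $Y$ be the union of the fibers $X^F_{v'}$ over the lattice points $v'$ between them. We claim that $Y\subseteq X^F_u$. Given $y\in Y$, take the $v'$ closest to $u$ with $y\in X^F_{v'}$. Since $v'$ is not a node, $(y,v')\notin P$ and $v'$ lies on no other bar. If $(y,v')$ is held along the bar, the choice of $v'$ gives $y\in X^F_u$. Otherwise $y$ is between two points of $Y$. Thus $Y$ rests on $X^F_u$, which proves the claim.

Now let $x\in X^F_v\setminus P_v$. Either $x$ is between two points of $X^F_v$, or $(x,v)$ is held along a bar. In the second case the claim gives $x\in X^F_u\cap X^F_w$ for the nodes $u,w$ next to $v$ on that bar. Lemma~\ref{lem:grid}(a) completes the proof.
\end{proof}

\subsection{Drawing a circuit in five dimensions}

Consider a box circuit with $N$ gates. By inserting trees of \emph{forks}, each with one input and two outputs, we arrange that every output is connected to at most one input. Label the gates, forks, and connections by distinct multiples of $10$ of size $O(N)$.

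We write the points of $\R^5$ as $(u_1,u_2,u_3,u_4,z)$ and call $z$ the \emph{level}. In $\R^4$, \emph{row} $s$ is the plane $u_3=u_4=s$, and \emph{column} $t$ is the plane $u_1=u_2=t$. They meet only in the \emph{port} $[t,s]=(t,t,s,s)$. An \emph{anchor} is a node that carries all of $U$. Nodes carry nothing unless stated otherwise.

\paragraph{The wires.}
A \emph{wire} lies at one level and joins two ports of a row or of a column. In the two free coordinates of that plane, it goes from its start $(a,a)$ to its end $(b,b)$ through the elbow $(\max\{a,b\},\min\{a,b\})$. Each of its two legs is prolonged by one unit in the direction of travel. The prolonged legs are bars. The start, the elbow, the end, and the two new tips are nodes, and the tips are anchors. The only ports on a wire are its start and its end.

\paragraph{The gates and forks.}
For a gate or fork with label $g$, we place nodes over $[g,g]$ as follows.
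\begin{center}
\begin{tabular}{l|l|l|l|l}
 & levels of nodes & inputs & outputs & carried set\\ \hline
box & $0$ & none & $0$ & the box, at level $0$\\
intersection & $-1,0,1$ & $-1,1$ & $0$ & none\\
union & $-1,0,1,2$ & $-1,0$ & $1$ & $U$, at level $2$\\
fork & $-1,0,1,2$ & $-1$ & $0,1$ & $U$, at level $2$
\end{tabular}
\end{center}

\paragraph{The connections.}
A connection $\gamma$ from the output of $g$ at level $z$ to the input of $h$ at level $z'$ is drawn as the chain of wires
\[
[g,g]\xrightarrow{\,z\,}[g,g+3z]\xrightarrow{\,0\,}[\gamma,g+3z]\xrightarrow{\,1\,}[\gamma,h+3z']\xrightarrow{\,0\,}[h,h+3z']\xrightarrow{\,z'}[h,h].
\]
Each arrow shows the level of its wire. The first wire is omitted if $z=0$, and the last if $z'=0$. When a wire at level $i$ is followed by a wire at level $j$, we have $|i-j|=1$, and we place an anchor at level $2j-i$ over their common port.

Over every port in use, the nodes now occupy consecutive levels, including level $0$. If there are several, we join them all by one bar, called a \emph{post}.

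\begin{lemma}\label{lem:layout}
These nodes and bars form a network. The nodes that carry a nonempty set can be partitioned into $11$ scattered sets.
\end{lemma}

\begin{proof}
Let $V_z\subseteq\R^4$ be the set of nodes at level $z$, and let $K_z$ be its union with the wires at that level. Since no output has level $-1$, the levels look as follows.
\begin{itemize}
\item $K_2$ and $K_{-2}$ consist of ports.
\item $K_0$ lies in rows, and each row in use contains just one wire or one port.
\item $K_1$ lies in columns, and each column in use contains just one wire or one port. A wire in the column of a gate or fork $g$ joins $[g,g]$ and $[g,g+3]$.
\item $K_{-1}$ lies in columns. The column of a connection contains one port. Any other column $g$ in use contains a wire from $[g,g-3]$ to $[g,g]$, and possibly the port $[g,g+3]$.
\end{itemize}
In particular, distinct wires are disjoint in $\R^5$, and (N1) holds.

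We first show that $\FH(V_z)=K_z$. The two lines of a wire are the zero set of a multi-affine function of their plane, and they meet the bounding box of the wire exactly in the wire. So a wire is the functional hull of its five nodes. By Observation~\ref{obs} applied to $u_3-u_4$, to $u_1-u_2$, or to both, the hull of $V_z$ can be taken in each row, column, or port separately. This leaves only the port $[g,g+3]$ at level $-1$. The function $(u_3-g-2)(u_4-g-2)$ is positive on all nodes of that column, so Observation~\ref{obs} separates this port from the wire.

Next, a point common to two of the sets $K_z$ is a port, and hence a node at both levels. The only case to check is that of two wires at levels $-1$ and $1$ in a column $g$. They lie in $\{u_4=g-3\}\cup\{u_3=g\}$ and in $\{u_4=g\}\cup\{u_3=g+3\}$. These sets meet in $(g,g)$ and $(g+3,g-3)$, and the latter point is on neither wire. Since the levels over a port are consecutive and include $0$, we get
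\[
K_{2}\subseteq K_{1},\qquad K_{-2}\subseteq K_{-1},\qquad K_1\cap K_{-1}\subseteq K_0 .
\]

Let $S_z$ be level $z$ of $\fh(V)$. It is empty for $|z|>2$, and it rests on $V_z\cup(S_{z-1}\cap S_{z+1})$. This gives $S_z\subseteq K_z$ first for $z=\pm2$, then for $z=\pm1$, and then for $z=0$. By Lemma~\ref{lem:grid}(b), $\FH(V)$ is a union of unit cells with vertices in $\fh(V)$. Such a cell at level $z$ lies in $K_z$. Such a cell extending from level $z$ to level $z+1$ projects into $K_z\cap K_{z+1}$, so it lies on a post. This proves (N2).

Finally, $V_2$ and $V_{-2}$ are scattered. At each of the other three levels, every row or column in the list above contains at most three carrying nodes. A set with at most one node from each of these planes is scattered by Observation~\ref{obs}. This gives $2+3\cdot3=11$ sets.
\end{proof}

\begin{lemma}\label{lem:represent}
The set $P\subseteq\Z^{k+5}$ defined by this network represents the circuit, with $v_g$ the output node of $g$.
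\end{lemma}

\begin{proof}
All fibers lie in $U$. Follow a connection through the starts, elbows, and ends of its wires. Every node after the first is between its predecessor and an anchor. By Lemma~\ref{lem:fibers}(a), the fibers $X^L$ can only grow along the way. For the same reason, an output fiber of a union or fork contains all its input fibers. The output fiber of an intersection contains the intersection of its input fibers, and that of a box contains the box. Hence $g\mapsto X^L_{v_g}$ is closed.

For the fibers $X^F$ we use Lemma~\ref{lem:fibers}(b). Every node of a connection after the first carries nothing. With one exception, it is interior to only one bar, on which it is next to its predecessor, so its fiber lies in that of the predecessor. The exception is the input at level $0$ of a union. Its fiber lies in $\fh(X^F_u\cup X^F_w)$, where $u$ is its predecessor and $w$ is the input at level $-1$.

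An output node is interior to no bar except its post. So the fiber of a box lies in the box, the output fiber of an intersection lies in both input fibers, and an output fiber of a union or fork lies in the fiber one level below. Hence $g\mapsto X^F_{v_g}$ is supported.
\end{proof}

\subsection{Generating many boxes from few points}

Listing the vertices of every box costs $2^k$ points per box. To obtain the right leading term when $k$ grows, we let the boxes share all but two of the points that generate them. We write $B(o,p)$ for the box with opposite vertices $o$ and $p$.

\begin{lemma}\label{lem:frame}
Let $o$ be a vertex of a box $Q\subseteq\Z^k$, and let $F$ be the set of points of $Q$ that agree with $o$ in some coordinate. Let $Z$ be a scattered subset of a box $W\subseteq\Z^c$, and let $p_v\in Q\setminus F$ for $v\in Z$. Then both $\lh$ and $\fh$ map the set $(F\times W)\cup\{(p_v,v):v\in Z\}$ to
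\[
(F\times W)\ \cup\ \bigcup_{v\in Z}B(o,p_v)\times\{v\}.
\]
\end{lemma}

\begin{proof}
All vertices of $B(o,p_v)$ except $p_v$ lie in $F$, so both hulls contain the displayed set. For the converse, assume that $o=0$ and that $Q$ lies in the nonnegative orthant. Let $S$ be the set of lattice points of the functional hull outside $F\times W$, and let $Z'$ be its projection to $\Z^c$.

Given $(x,v)\in S$, choose $(x',v)\in S$ with $x'\ge x$ maximal in the coordinatewise order. This point is not held in any of the first $k$ directions. So either $v\in Z$ and $x'=p_v$, or $v$ is between two points of $Z'$. Thus $Z'$ rests on $Z$, and $Z'\subseteq Z$. Since $Z$ has no aligned points, the second case never occurs, and $x\in B(o,p_v)$.
\end{proof}

We call $F\times W$ the \emph{frame}. It is a union of faces of $Q\times W$, so it can be replaced by at most $2^{k+c}$ vertices.

Let $P$ be as in Lemma~\ref{lem:represent}, let $Z_1,\dots,Z_{11}$ be the scattered sets of Lemma~\ref{lem:layout}, and let $W\subseteq\Z^5$ be a box containing them. For each $j$ we form two sets as in Lemma~\ref{lem:frame}, with $Z=Z_j$:
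\begin{itemize}
\item $P_j^-$ uses $Q=\{-1,\dots,M\}^k$, its lowest vertex $o$, and the highest vertices $p_v$ of the boxes $P_v$;
\item $P_j^+$ uses $Q=\{0,\dots,M+1\}^k$, its highest vertex $o$, and the lowest vertices $p_v$ of the boxes~$P_v$.
\end{itemize}
The intersection of their hulls lies in $U\times W$, so it misses both frames. It is therefore exactly $\bigcup_{v\in Z_j}P_v\times\{v\}$.

Now take the nodes $0,\pm e_1,\dots,\pm e_{11}$ in $\Z^{11}$, with a bar from $-e_j$ to $e_j$ for each $j$. This is a network, because the product of any two distinct coordinates vanishes on the nodes. Let $\pm e_j$ carry $P_j^\pm$. By Lemma~\ref{lem:fibers}, the fibers over the origin satisfy $X^L_0\supseteq\lh(P)$ and $X^F_0\subseteq\fh(P)$. So the new set also represents the circuit. Replacing boxes and frames by vertices, we obtain the following.

\begin{theorem}\label{thm:represent}
Every box circuit with $N$ gates in $\{0,\dots,M\}^k$ is represented by
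\begin{enumerate}
\item[(i)] a set of $O(2^kN)$ points in $\Z^{k+5}$, and
\item[(ii)] a set of $O(2^k+N)$ points in $\Z^{k+16}$.
\end{enumerate}
The coordinates have size $O(M+N)$. Each set can be constructed in time equal to the bound on its size times $(k\log(M+N))^{O(1)}$.
\end{theorem}

\section{Lower bounds}\label{sec:lower}

\subsection{Circuits on the hypercube}

A \emph{cube circuit} of dimension $\ell$ is a finite set of Boolean gates, with cycles allowed. Each gate $g$ has a copy $g(y)$ at every \emph{site} $y=(y_0,\dots,y_{\ell-1})\in\{0,1\}^\ell$, and has one of four forms:
\[
g(y)=y_p,\qquad g(y)=\neg h(y),\qquad g(y)=h(y)\wedge h'(y),\qquad g(y)=h(\flip_p y).
\]
Here $h,h'$ are gates, and $\flip_p$ changes bit $p$. Initially no copy has a value. A copy of the first form \emph{settles} to $y_p$ at once. A copy of the second or fourth form settles when its input has settled. A conjunction settles to $0$ when some input has settled to $0$, and to $1$ when both have settled to $1$. Some copies may never settle.

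\begin{lemma}\label{lem:cube}
Consider a cube circuit of dimension $\ell\ge1$ with $s$ gates. Let $k,b$ be positive integers with $(k-1)b\ge\ell$, and put $M=k2^b+1$. There are an explicit injection $\code\colon\{0,1\}^\ell\to\{0,\dots,M\}^k$ and a box circuit with $O((s+\ell^2)M)$ gates, constructible in nearly linear time, with the following property. For each $g$ it has a gate that accepts $\code(y)$ if $g(y)$ settles to $1$, and rejects $\code(y)$ if $g(y)$ settles to~$0$.
\end{lemma}

\begin{proof}
Call a subset of $\{1,\dots,M-1\}^k$ \emph{flat} if the sum of the coordinates is constant on it. Flat sets are scattered. An acyclic part of a box circuit can be evaluated by applying $\lh$ after each gate, or by applying $\fh$ after each gate. We say that it \emph{computes} a set if both evaluations give that set. A union or intersection whose result is flat is computed by one gate.

\emph{Translations.} Let $X$ and $X+\delta e_i$ be flat, with $\delta\ne0$. Let $H$ be the facet $x_i=0$ of $U$ if $\delta<0$, and the facet $x_i=M$ if $\delta>0$. For each $a$ with $1\le a,\,a+\delta\le M-1$, form $X_a=X\cap\{x_i=a\}$ and then $X_a\cup H$. The projection of $X_a$ along $e_i$ has constant coordinate sum, so it is scattered. By Lemma~\ref{lem:frame} with a one-dimensional $Q$, both hulls of $X_a\cup H$ consist of $H$ and the perpendicular segments from $X_a$ to $H$. Intersecting with the box $U\cap\{x_i=a+\delta\}$ gives $X_a+\delta e_i$. Taking the union over $a$, we compute $X+\delta e_i$ with $O(M)$ gates that do not depend on $X$.

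\emph{The code.} Write $p=(i-1)b+j$ with $0\le j<b$, and put
\[
\tau_p=2^j(e_i-e_k),\qquad \code(y)=(1,\dots,1,k2^b)+\sum_py_p\tau_p .
\]
This map is injective and its image $C$ is flat. If $X$ and $X\pm\tau_p$ both lie in $C$, the latter is computed from $X$ by two translations along axes, and the intermediate set is flat.

Let $C_{p,\beta}=\{\code(y):y_p=\beta\}$. Starting from the one-point box $\{\code(0)\}$, we compute $C$ by applying $X\mapsto X\cup(X+\tau_p)$ once for each $p$. Skipping one $p$ gives $C_{p,0}$, and $C_{p,1}=C_{p,0}+\tau_p$. All these sets together take $O(\ell^2M)$ gates.

\emph{The simulation.} For each $g$ and $\beta\in\{0,1\}$ we create a gate $Y_{g,\beta}=C\cap\Phi_{g,\beta}$, where $\Phi_{g,\beta}$ is an acyclic part that computes the following set from subsets $Y_{h,\cdot},Y_{h',\cdot}$ of $C$:
\[
\begin{array}{ll}
g(y)=y_p: & \Phi_{g,\beta}=C_{p,\beta},\\[2pt]
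g(y)=\neg h(y): & \Phi_{g,\beta}=Y_{h,1-\beta},\\[2pt]
g(y)=h(y)\wedge h'(y): & \Phi_{g,1}=Y_{h,1}\cap Y_{h',1},\qquad \Phi_{g,0}=Y_{h,0}\cup Y_{h',0},\\[2pt]
g(y)=h(\flip_py): & \Phi_{g,\beta}=\bigl((Y_{h,\beta}\cap C_{p,0})+\tau_p\bigr)\cup\bigl((Y_{h,\beta}\cap C_{p,1})-\tau_p\bigr).
\end{array}
\]
We use the same names for these gates and the sets assigned to them. Both evaluations are monotone. So in a closed assignment, $Y_{g,\beta}$ contains the value of $\Phi_{g,\beta}$ on the sets $Y\cap C$. In a supported assignment, all the sets $Y$ lie in $C$, and $Y_{g,\beta}$ is contained in the value of $\Phi_{g,\beta}$ on them.

Suppose that $g(y)$ settles to $\beta$. By induction on the order of settling, the four rules give $\code(y)\in Y_{g,\beta}$ in every closed assignment, and $\code(y)\notin Y_{g,1-\beta}$ in every supported assignment. Hence $Y_{g,1}$ is the required gate.
\end{proof}

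\subsection{Simulating a random access machine}

Heath~\cite{Heath}, building on~\cite{HKO}, simulates random access by cyclic circuits. He combines a permutation network, which routes each request before the later ones are known, with a tree stored in single-use memory cells. We use the same two ideas. We give the details because we need the result to be a cube circuit with very few gates.

Identify the sites with the integers $0,\dots,2^\ell-1$, and call a tuple of gates a \emph{word}. Any acyclic Boolean circuit can be applied at all sites to some words and to $y$, and its outputs settle wherever its inputs do. A \emph{multiplexer} $(\sigma\wedge X)\vee(\neg\sigma\wedge X')$ settles as soon as the selector $\sigma$ and the selected input have settled. All case distinctions below are made by multiplexers.

For a fixed mask $\mu$, the word $X(y\oplus\mu)$ is obtained from $X$ by flips. For $y>0$ we have $y-1=y\oplus(2^{j+1}-1)$, where $j$ is the position of the lowest $1$ of $y$. Selecting among these $\ell$ masks gives a word that settles at $y$ to $X(y-1)$ whenever the latter settles.

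\begin{lemma}\label{lem:lookup}
Let $A$ and $D$ be words of $\ell$ and $w$ gates in a cube circuit. By adding $(\ell w)^{O(1)}$ gates we obtain a word $J$ with the following property for every site $t$. If $A(0),\dots,A(t)$ settle to distinct values and $D(A(t))$ settles, then $J(t)$ settles to $D(A(t))$.
\end{lemma}

\begin{proof}
Fix $t$; the construction will not depend on it. Regard $A(0),\dots,A(t)$ as packets, each to be sent to the site that it names. We use rounds $r=\ell,\ell-1,\dots,1$. In round $r$ the sites are cut into consecutive \emph{blocks} of length $2^r$. At its beginning, every packet is in the block that contains its address, and the packets of each block fill an initial segment of it.

For a packet, let $x$ be its offset in the block, and let its \emph{type} be bit $r-1$ of its address. Let $\kappa$ be the number of packets of type $1$ before it in the block. This number is $0$ at offset $0$ and is otherwise obtained from the preceding site, so it settles at all occupied sites. Attach to the packet the target offset
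\[
\delta=x-\kappa\quad\text{for type }0,\qquad\qquad\delta=2^r-1-\kappa\quad\text{for type }1.
\]
Consider the packets with a given value of $\lfloor x/2^j\rfloor$, where $j\le r$. Suppose that they are preceded by $i_0$ packets of type $0$ and $i_1$ packets of type $1$. Then $i_0+i_1\equiv0\pmod{2^j}$, so modulo $2^j$ their targets are $i_0,i_0+1,\dots$ and $i_0-1,i_0-2,\dots$. There are at most $2^j$ such packets. Hence their targets are distinct modulo $2^j$.

The packets move in stages $j=0,\dots,r-1$. Before stage $j$, each packet is at offset $2^j\lfloor x/2^j\rfloor+(\delta\bmod2^j)$. Stage $j$ pairs the sites that differ only in bit $j$, and exchanges their contents if bit $j$ of the target at the \emph{lower} site is $1$. A packet at the lower site is thus placed correctly. Suppose that the upper site holds a packet. Then the interval of $2^j$ sites preceding its own was full at the start of the round, and it still is. So the lower site holds a packet too. The two targets agree modulo $2^j$ and differ modulo $2^{j+1}$, so both packets are placed correctly. In particular, the selector of a pair settles whenever the pair holds a packet.

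After these stages each packet is at offset $\delta$. As the addresses are distinct, a block has at most $2^{r-1}$ packets of each type. One more stage reverses the upper half of each block, using the mask $2^{r-1}-1$. This establishes the conditions for round $r-1$.

At the end, the packet from site $t$ is at site $A(t)$, and all selectors on its path have settled. Let $J$ be the result of applying the same stages to $D$, with the same selectors, in reverse order. This carries $D(A(t))$ back to site $t$.
\end{proof}

\begin{lemma}\label{lem:ram}
Fix a RAM that, on inputs of $\nu$ bits, uses words of $O(\nu)$ bits and answers $0$ or $1$ within $2^\nu\nu^{O(1)}$ steps. Given an input, we can construct in $\nu^{O(1)}$ time a cube circuit of dimension $\ell=\nu+O(\log\nu)$, a gate $g$, and a site $y$ such that $g(y)$ settles to the answer.
\end{lemma}

\begin{proof}
We first rewrite the computation as a sequence of \emph{records} $R_0,\dots,R_{T-1}$ of $\nu^{O(1)}$ bits each. A record $R_{t-1}$ may request one record of index less than $t$. The record $R_t$ is computed from $t$, $R_{t-1}$, and the requested record, and \emph{no record is requested twice}.

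To this end, keep the memory in a binary trie of depth $O(\nu)$, indexed by addresses. Each trie node is stored in its own record and refers to its children by their indices, with a null pointer for an untouched subtree. Every record also holds the registers, the index of the root, and some workspace. To read or write a memory cell, request the existing nodes on its path one by one, and collect them in the workspace. Then store a new version of the whole path in fresh records, from the leaf up. The requested nodes become unreachable, so they are never requested again.

The record $R_0$ contains the input, which is first copied to memory. After halting, the answer is passed on unchanged. A machine step takes $O(\nu)$ records, so we can take $T=2^{\ell-1}$ with $\ell=\nu+O(\log\nu)$. The transition $\Delta$ that produces $R_t$ is computable in $\nu^{O(1)}$ time, so we can construct an acyclic circuit of size $\nu^{O(1)}$ for it.

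We now define words $R$ and $A$, and let $J$ be given by Lemma~\ref{lem:lookup} with $D=R$. Put
\[
R(0)=R_0,\qquad R(y)=\Delta\bigl(y,R(y-1),J(y)\bigr)\ \text{ for }0<y<T,\qquad R(y)=0\ \text{ for }y\ge T.
\]
Let $A(y)$ be the index requested by $R(y-1)$ if $0<y<T$ and there is a request. Otherwise let $A(y)=y\oplus T$.

Suppose that $R(0),\dots,R(t-1)$ settle to $R_0,\dots,R_{t-1}$, where $0<t<T$. Then $A(0),\dots,A(t)$ settle to distinct values, and $A(t)<t$ or $A(t)\ge T$. So $J(t)$ settles to $R(A(t))$, and $R(t)$ settles to $R_t$. By induction $R(T-1)$ settles, and one of its bits is the answer.
\end{proof}

\subsection{Deciding membership}

We use the following form of the time hierarchy theorem for RAMs~\cite{CR}.

\begin{lemma}\label{lem:hierarchy}
Some language $\Lambda$ is decided by a RAM as in Lemma~\ref{lem:ram}, but by no RAM with words of $\nu^{O(1)}$ bits in $2^{\nu-\sqrt\nu}\nu^{O(1)}$ time.
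\end{lemma}

\begin{proof}
Fix a standard instruction set and an encoding of its programs that allows padding. Let $\Lambda$ contain a string of length $\nu$ unless the program that it encodes, run on this string with words of $2\nu$ bits, accepts within $2^\nu$ steps. An interpreter decides $\Lambda$ in the required time. A machine of the second kind can be simulated by a standard program with slowdown $\nu^{O(1)}$, keeping its memory in a trie. That program disagrees with $\Lambda$ on its own sufficiently long encodings.
\end{proof}

Given a string of length $\nu$, apply Lemma~\ref{lem:ram}, Lemma~\ref{lem:cube}, and Theorem~\ref{thm:represent}. The box circuit has $N=2^b\nu^{O(1)}$ gates. We obtain a set $P$ and a point $q$ such that $q\in\LH(P)$ if the string is in $\Lambda$, and $q\notin\FH(P)$ if it is not. We call the task of distinguishing the case $q\in\LH(P)$ from the case $q\notin\FH(P)$ \emph{gap membership}. A membership test for any hull between $\LH$ and $\FH$ solves it. It remains to choose $k$ and $b$.

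First let $d\ge8$ be fixed. Take $k=d-5$ and $b=\lceil\ell/(d-6)\rceil$, and use Theorem~\ref{thm:represent}(i). Both $n=|P|$ and the construction time are at most $2^{\nu/(d-6)}\nu^{O(1)}$. An algorithm running in $O(n^{d-6-\varepsilon})$ time, with $0<\varepsilon<1$, would decide $\Lambda$ in $2^{\nu-\varepsilon\nu/(d-6)}\nu^{O(1)}$ time. This contradicts Lemma~\ref{lem:hierarchy}, and proves the following.

\begin{theorem}\label{thm:fixed}
Let $d\ge8$ and $\varepsilon>0$. No algorithm solves gap membership for $n$ points in $\R^d$ in $O(n^{d-6-\varepsilon})$ time.
\end{theorem}

Now take $k-1=b=\lceil\sqrt\ell\,\rceil$ and use Theorem~\ref{thm:represent}(ii). The construction takes $2^{O(\sqrt\nu)}$ time. We have $d=b+17$ and $b\le\log n\le\lambda$, where $\lambda=\sqrt\nu+c_1\log\nu$ for a constant $c_1$. Put $c_0=4c_1+4$. The function $u^2-c_0u\log u$ is increasing for large $u$. So for large $\nu$,
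\[
\log\bigl(n^{\log n-c_0\log\log n}\bigr)\le\lambda^2-c_0\lambda\log\lambda\le\nu+\Bigl(2c_1+1-\frac{c_0}{2}\Bigr)\sqrt\nu\,\log\nu\le\nu-\sqrt\nu .
\]
Lemma~\ref{lem:hierarchy} now gives the lower bound that matches Theorem~\ref{thm:upper}.

\begin{theorem}\label{thm:unbounded}
There is a constant $c_0$ such that no algorithm solves gap membership in time $O(n^{\log n-c_0\log\log n})$, even when $d\le\log n+17$. In particular, neither membership in $\LH(P)$ nor membership in $\FH(P)$ can be decided in polynomial time.
\end{theorem}

\subsection{Computing the volume}

Let $(P,q)$ be an integer instance of gap membership in $\R^d$, scaled so that all coordinates are even. Put $W=q+\{0,1\}^d$ and
\[
P'=(P\times\{0\})\ \cup\ \bigl((W\setminus\{q\})\times\{1\}\bigr)\ \cup\ (W\times\{2\}).
\]
If $q\in\LH(P)$, then $\LH(P')$ contains $(q,1)$, and hence a unit cube of dimension $d+1$.

Suppose that $q\notin\FH(P)$. Every point of $W$ lies in a cell of the even grid that has $q$ as a vertex, so $W$ misses $\FH(P)$ by Lemma~\ref{lem:grid}(b). Lemma~\ref{lem:fibers}, applied to the single bar with nodes $0,1,2$, gives $X^F_1\subseteq\fh(W\setminus\{q\})=W\setminus\{q\}$. A full-dimensional unit cell of $\FH(P')$ would need $2^d$ points in this fiber, so $\FH(P')$ has volume zero. Adding $O(2^d)$ points changes the sizes of our instances only by a constant factor. We have proved the following.

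\begin{corollary}\label{cor:volume}
For any hull between $\LH$ and $\FH$, deciding whether its volume is positive requires $n^{\log n-O(\log\log n)}$ time. For fixed $d\ge9$ and $\varepsilon>0$, it cannot be done in $O(n^{d-7-\varepsilon})$ time. The same holds for approximating the volume within any factor.
\end{corollary}

\subsection{Points in general position}

We say that a set is in \emph{general position} if no two of its points agree in any coordinate. Such a set equals its ortho-convex hull, but its functional hull can be larger; see~\cite{MP} for examples in dimensions two and three. We need examples in every dimension.

\begin{lemma}\label{lem:cluster}
Let $B$ be a box in the interior of a box $B'\subseteq\R^d$. There is a finite set $Q\subseteq B'$ in general position with $B\subseteq\FH(Q)$. Its coordinates can be chosen to avoid any given finite set of values.
\end{lemma}

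\begin{proof}
It suffices to find one set in general position whose functional hull has an interior point. Indeed, the hull then contains a full-dimensional cell of the grid spanned by the set. By Lemma~\ref{lem:monotone}, we may stretch this cell over $B$ while moving all coordinates to admissible values inside $B'$.

We use induction on $d$, the case $d=1$ being clear. Take indices modulo $d$. Let $B_i$ be the box centered at the origin whose half-width in direction $j$ is the element of $\{1,\dots,d\}$ congruent to $i-j$. Let $\pi_i$ forget coordinate $i$. Then $\pi_i(B_i)$ lies in the interior of $\pi_i(B_{i+1})$. By induction there are sets $Q_i^+,Q_i^-\subseteq\pi_i(B_{i+1})$ whose functional hulls contain $\pi_i(B_i)$. Lift the points of $Q_i^+$ to heights $x_i>d+1$, and those of $Q_i^-$ to heights $x_i<-d-1$. All choices can be made so that the set $Q$ of lifted points is in general position.

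Let $W$ be the set of vertices of $B_1,\dots,B_d$. The hull $\FH(Q\cup W)$ contains $B_{i+1}$, so it contains the perpendicular segment from each lifted point of $Q_i^\pm$ to the hyperplane $x_i=0$. It therefore contains copies of $Q_i^\pm$ at the heights $x_i=\pm(d+1)$, and hence copies of $\pi_i(B_i)$ at both heights.

Let $G\supseteq Q\cup W$ be a grid that has the values $\pm(d+1)$ in every coordinate, and put $S=\FH(Q\cup W)\cap G$. The set $S$ rests on $Q\cup W$, and we have just seen that every point of $W$ is between two points of $S$. So $S$ rests on $Q$, and $B_1\subseteq\FH(Q)$.
\end{proof}

Fix $d$. By Lemmas~\ref{lem:cluster} and~\ref{lem:monotone}, there are an integer $L$ and a set $Q\subseteq\{-L,\dots,L\}^d$ in general position with $[-1,1]^d\subseteq\FH(Q)$. Given integer points $P=\{p_1,\dots,p_n\}$ and $q$, put $K=4(L+1)(n+1)$, $q'=Kq$, and
\[
P'=\{Kp_j+(n+1)u+(j,\dots,j):1\le j\le n,\ u\in Q\}.
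\]
This set has $O(n)$ points, and residues modulo $n+1$ show that $P'\cup\{q'\}$ is in general position. Each point $Kp_j$ lies in the functional hull of its own copy of $Q$, so $q\in\FH(P)$ implies $q'\in\FH(P')$. Conversely, dividing by $K$ and rounding to the nearest integer maps $P'$ onto $P$ and $q'$ to $q$. So Lemma~\ref{lem:monotone} gives the opposite implication. Together with Theorem~\ref{thm:fixed}, this yields the last result.

\begin{corollary}\label{cor:generic}
Let $d\ge8$ and $\varepsilon>0$. No algorithm decides in $O(n^{d-6-\varepsilon})$ time whether $q\in\FH(P)$, even when $P\cup\{q\}\subseteq\R^d$ is in general position.
\end{corollary}

\end{document}
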